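\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tom}{\tilde\omega}
\newcommand{\dist}{\operatorname{dist}}

\title[Uniform minimality and interpolation in several variables]
{Uniform minimality and interpolation in Fock and Bergman spaces of several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
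We determine when uniform minimality of a family of reproducing kernels implies interpolation in the Fock spaces of $\C^n$ and in the weighted Bergman spaces of the polydisc $\DD^m$. In one variable this was done by Schuster and Seip. In general the implication holds for the exponent $p$ exactly when $p\le 2n/(2n-1)$, respectively $p\le m/(m-1)$. For $p=2$ it is therefore true in the bidisc, and false in the tridisc and in $\C^2$. As a consequence, there is a uniformly minimal Carleson sequence that is not interpolating for the Hardy space $H^2(\DD^6)$. We also obtain a Balian--Low theorem for uniformly minimal Gabor systems on the line.
\end{abstract}

\maketitle

\section{Introduction}

Carleson's theorem \cite{Ca} identifies the interpolating sequences $S$ for the bounded analytic functions on the unit disc $\DD$ by the condition
\[
 \inf_{a\in S}\ \prod_{b\in S,\ b\ne a}\Big|\frac{a-b}{1-\bar a b}\Big|>0 .
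\]
This condition only asks that the data concentrated at a single point can be interpolated, with a bound independent of the point. A sequence with this property is called \emph{dual bounded}, or weakly interpolating. Equivalently, the normalized reproducing kernels at $S$ are uniformly minimal. Shapiro and Shields \cite{SS} showed that dual boundedness also characterizes interpolation in the Hardy spaces $H^p(\DD)$. Schuster and Seip proved the same for the Bergman spaces of the disc when $p<\infty$ \cite{SchS1}, and for the Fock spaces of the plane when $p\le2$ \cite{SchS2}. For $p>2$ the critical square lattice is a counterexample in the Fock space.

These results rest on zero divisors and on the density theorems of one complex variable. A method that needs neither was introduced by Amar \cite{Am08} and adapted to backward shift invariant spaces by Amar and Hartmann \cite{AH}. One multiplies each function of the dual system by a kernel of an auxiliary space, and estimates sums of the products by the inequalities of H\"older and Khinchin. Dual boundedness then gives interpolation, but in a larger space. In the polydisc, for example, a Carleson sequence that is dual bounded in $H^p$, $p\le 2$, is interpolating for $H^s$ when $1\le s<p$; see \cite{Am08,Am19}.

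This leaves open whether the space has to be enlarged, that is, whether the theorems of Schuster and Seip hold in several variables. We settle this problem for $\C^n$ and for the polydisc. Let $F^p(\C^n)$ be the space of entire functions $f$ with $fe^{-\pi|z|^2/2}\in L^p$. For $\alpha>-1$, let $A^p_\alpha(\DD^m)$ be the space of holomorphic functions that are $p$-th power integrable against $\prod_i(1-|z_i|^2)^\alpha$. The following is a special case of our main result.

\begin{theorem}\label{thm:intro}
Let $1<p<\infty$.
\begin{enumerate}
\item Every dual bounded sequence for $F^p(\C^n)$ is interpolating if and only if $p\le \frac{2n}{2n-1}$.
\item Every dual bounded sequence for $A^p_\alpha(\DD^m)$ is interpolating if and only if $p\le\frac{m}{m-1}$. (There is no restriction when $m=1$.)
\end{enumerate}
\end{theorem}

So the different behaviour of Bergman and Fock spaces in one variable is an instance of a single rule, in which a disc counts for one dimension and a plane for two. When $p=2$ the implication holds up to dimension two and fails from dimension three on, as does the recurrence of random walk. The counterexamples carry over to Hardy spaces, where they show that Amar's theorem cannot in general be extended to $s=p$.

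To our knowledge, in two or more variables the problem was undecided for all $1<p\le2$ in the Fock space and for all $1<p<\infty$ in the Bergman space. For $F^p(\C^n)$ there are sufficient conditions for interpolation \cite{MT} and necessary density conditions \cite{Li,GHOR}, but density does not characterize interpolation. Uniform minimality is known to imply interpolation in complete Pick spaces \cite{CDH}, a class that contains none of our spaces. For Hardy spaces of the polydisc, Chalmoukis and Dayan \cite{CD} showed that an interpolating sequence need not be a Carleson sequence. That concerns the upper estimate for sums of kernels, whereas our examples violate the lower one.

Both halves of the proof start from the products of \cite{Am08,AH}. In the positive direction we use auxiliary kernels that are bounded, so that nothing is lost in the exponent or in the weight. They control only the points of $S$ lying at one scale. The scales form a copy of $\Z^N$, and we join them by a commutator argument of the kind used by Sj\"ostrand \cite{Sj} and in \cite{GOR}, with the logarithmic cut-off of classical potential theory. In the negative direction we multiply an approximate dual function in one variable by correcting factors in the other variables, and sum a telescoping series. Thresholds of Sobolev type between minimality and the Riesz property have appeared before for lattice Gabor systems, in the work of Nitzan and Olsen \cite{NO}.

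Section \ref{sec:prelim} introduces the spaces and collects the kernel estimates. Section \ref{sec:one} treats sequences of critical density in one variable. Section \ref{sec:main} contains the main result, Theorem \ref{thm:main}, and its consequences for Hardy spaces and Gabor systems.

\section{Preliminaries}\label{sec:prelim}

\subsection{The spaces and their kernels}

Throughout, $1<p<\infty$ and $1/p+1/q=1$. Let $\Omega=\Omega_1\times\dots\times\Omega_r$, where $m$ of the factors are equal to $\DD$ and the other $n$ are equal to $\C$. Put
\[
 N=m+2n .
\]
Each factor carries a measure $\mu$, a weight $\omega$, a kernel $P$ and a \emph{scale function} $s$. On $\DD$ we fix $\beta>1/p$ and set
\begin{gather*}
 d\mu=\frac{dA}{\pi(1-|z|^2)^2},\qquad \omega(z)=(1-|z|^2)^\beta,\qquad
 s(z)=\Big\lfloor\log_2\frac1{1-|z|^2}\Big\rfloor,\\
 P(z,w)=(\beta+1)\frac{(1-|z|^2)^\beta(1-|w|^2)^2}{(1-z\bar w)^{\beta+2}} .
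\end{gather*}
On $\C$ we fix $\tau>0$ and set
\begin{gather*}
 d\mu=dA,\qquad \omega(z)=e^{-\tau|z|^2/2},\qquad
 s(z)=(\lfloor\operatorname{Re}z\rfloor,\lfloor\operatorname{Im}z\rfloor),\\
 P(z,w)=\frac\tau\pi\, e^{\tau(z\bar w-|z|^2/2-|w|^2/2)} .
\end{gather*}
The parameters may change from one factor to another. On $\Omega$ we take for $\mu,\omega,P$ the products of these objects, and for $s:\Omega\to\Z^N$ the vector of all the scales. The lattice $\Z^N$ carries the $\ell^1$ norm. Our space is
\[
 X^p=\{f\in\operatorname{Hol}(\Omega):\ \|f\|:=\|f\omega\|_{L^p(\mu)}<\infty\}.
\]
The choices $m=0$, $\tau=\pi$ and $n=0$, $\beta=(\alpha+2)/p$ give the spaces of Theorem \ref{thm:intro}.

We recall two standard facts (see \cite{HKZ,Zhu}). Evaluation at $a$ has norm comparable to $1/\omega(a)$ on $X^p$. If $f$ is holomorphic and $f\omega$ is bounded, in particular if $f\in X^p$, then
\begin{equation}\label{eq:repr}
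 (f\omega)(z)=\int_\Omega P(z,w)(f\omega)(w)\,d\mu(w).
\end{equation}

Distances are hyperbolic in the discs and Euclidean in the planes, and on $\Omega$ we take their maximum. A sequence is \emph{separated} if the distances between its points are bounded below.

\begin{lemma}\label{lem:schur}
There are $\eta>0$ and a kernel $Q$ with
\[
 |P(z,w)|\,e^{\eta|s(z)-s(w)|}\le Q(z,w)
\]
and the following properties, for every separated sequence $S$. The operator $g\mapsto\int Q(\cdot,w)g(w)\,d\mu(w)$ is bounded from $L^p(\mu)$ to $L^p(\mu)$ and from $L^p(\mu)$ to $\ell^p(S)$. The operator $v\mapsto\sum_{b\in S}v_bQ(\cdot,b)$ is bounded from $\ell^p(S)$ to $L^p(\mu)$.
\end{lemma}

\begin{proof}
On $\C$ we have $|P(z,w)|=\frac\tau\pi e^{-\tau|z-w|^2/2}$, and we take $Q=Ce^{-|z-w|}$. This kernel is bounded on $L^p$.

On $\DD$ choose $0<\delta<\min(1,\beta-1/p)$ and $\eta\le\delta\log2$. We take for $Q$ a multiple of the sum of the two kernels
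\[
 \frac{(1-|z|^2)^{u}(1-|w|^2)^{v}}{|1-z\bar w|^{u+v}},\qquad (u,v)=(\beta\pm\delta,\,2\mp\delta).
\]
Recall the estimate
\[
 \int_\DD\frac{(1-|w|^2)^{x}}{|1-z\bar w|^{x+y}}\,d\mu(w)\lesssim(1-|z|^2)^{-y}
 \qquad(x>1,\ y>0).
\]
Since $u>1/p$ and $v>1/q$, it shows that Schur's test applies to both kernels, with the test function $(1-|z|^2)^{1/(pq)}$.

On $\Omega$ we take the product kernel, which is bounded on $L^p(\mu)$ by Fubini's theorem. It changes by a bounded factor when $z$ or $w$ moves a distance at most $1$. Replacing the points of $S$ by disjoint balls of a fixed radius therefore gives the two discrete statements.
\end{proof}

In particular, the operator
\begin{equation}\label{eq:proj}
 \Pi g=\frac1\omega\int_\Omega P(\cdot,w)g(w)\,d\mu(w)
\end{equation}
is bounded from $L^p(\mu)$ to $X^p$. By \eqref{eq:repr}, the map $f\mapsto(f\omega)|_S$ is bounded from $X^p$ to $\ell^p(S)$ whenever $S$ is separated.

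\subsection{Dual boundedness and interpolation}

\begin{definition}
A sequence $S$ of distinct points of $\Omega$ is \emph{interpolating} for $X^p$ if for each $v\in\ell^p(S)$ there is $f\in X^p$ with $f\omega=v$ on $S$. It is \emph{dual bounded} if there are $\rho_a\in X^p$, $a\in S$, with
\[
 (\rho_a\omega)(b)=\delta_{ab}\quad(b\in S),\qquad \sup_{a\in S}\|\rho_a\|<\infty .
\]
\end{definition}

By the Hahn--Banach theorem, $S$ is dual bounded exactly when the normalized evaluations at $S$ are uniformly minimal in $(X^p)^*$. By the closed graph theorem, an interpolating sequence admits solutions with $\|f\|\lesssim\|v\|_p$, so it is dual bounded.

A dual bounded sequence is separated. Indeed, on the ball of radius $1$ about $a$ we have $\omega\simeq|e_a|$ for a zero-free holomorphic function $e_a$. (It is a constant on $\DD$, and $e^{-\tau z\bar a+\tau|a|^2/2}$ on $\C$.) The function $\rho_ae_a$ is uniformly bounded on this ball, has modulus comparable to $1$ at $a$, and vanishes at the other points of $S$. The Schwarz lemma gives the claim.

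For a finitely supported sequence $d$ on $S$, put
\[
 L_df=\sum_{b\in S}d_b\,(f\omega)(b).
\]
If $S$ is separated then $\|L_d\|\lesssim\|d\|_q$, and by duality $S$ is interpolating if and only if
\begin{equation}\label{eq:lower}
 \|d\|_q\lesssim\|L_d\|\qquad\text{for all finitely supported }d .
\end{equation}
For $p=2$ this says that the normalized kernels at $S$ form a Riesz sequence.

\subsection{Auxiliary kernels}

For $a\in\Omega$ let
\[
 K_a(z)=\prod_{i:\ \Omega_i=\DD}\Big(\frac{1-|a_i|^2}{1-\bar a_iz_i}\Big)^2,
\]
with $K_a=1$ if $m=0$. Then $K_a$ is holomorphic, $K_a(a)=1$ and $|K_a|\le4^m$.

\begin{lemma}\label{lem:layer}
If $S$ is separated, then $\sum_{a\in S,\ s(a)=j}|K_a(z)|^q\le C$ for all $z\in\Omega$ and $j\in\Z^N$.
\end{lemma}

\begin{proof}
The set $\{s=j\}$ is a product of unit squares and annuli (or central discs). Cut each annulus of scale $j_i$ into $2^{j_i}$ equal sectors. The resulting cells have bounded diameter, so each contains a bounded number of points of $S$. If $a_i$ lies $l$ sectors away from the direction of $z_i$, the $i$-th factor of $K_a(z)$ is $O((1+l)^{-2})$. Summing over the cells proves the lemma.
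\end{proof}

\section{Critical sequences in one variable}\label{sec:one}

In this section $\Omega$ is $\DD$ or $\C$. We take a sequence that just fails to be interpolating, split it into two halves, and measure how well a point mass on one half can be interpolated by functions vanishing on the other.

We factor the weight as $\omega=\nu\tom$. In the plane we may assume after a dilation that $\tau=\pi$, and we put
\[
 \nu=\tom=e^{-\pi|z|^2/4},\qquad \vp_a(z)=z-a .
\]
In the disc we put $\gamma=\frac12(\beta-\frac1p)>0$ and
\[
 \nu=(1-|z|^2)^\gamma,\qquad \tom=(1-|z|^2)^{\gamma+1/p},\qquad
 \vp_a(z)=\frac{z-a}{1-\bar az}.
\]
In both cases $\tom$ is again a weight of the kind considered in Section \ref{sec:prelim}. The objects attached to it are denoted by $\tilde P,\tilde Q,\tilde\Pi,\tilde\eta$.

The functions in the next lemma are classical. They come from the Weierstrass $\sigma$-function, and from products of the type used by Horowitz \cite{Ho} and Seip \cite{Se}.

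\begin{lemma}\label{lem:crit}
There are holomorphic functions $A_0,A_1$ on $\Omega$, with disjoint zero sets $\Lambda_0,\Lambda_1$, such that for $j=0,1$:
\begin{itemize}
\item[(i)] $\Lambda=\Lambda_0\cup\Lambda_1$ is separated, and $|A_j|\nu\lesssim1$ on $\Omega$;
\item[(ii)] $|(A_j/\vp_a)(a)|\,\nu(a)\gtrsim1$ and $|A_{1-j}(a)|\,\nu(a)\gtrsim1$ for $a\in\Lambda_j$;
\item[(iii)] $\Lambda$ is not interpolating for $X^p$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The plane.} The $\sigma$-function of $\Z[i]$ satisfies $|\sigma(z)|\simeq\dist(z,\Z[i])\,e^{\pi|z|^2/2}$ (see \cite{Zhu}). Put
\[
 A_0(z)=\sigma\Big(\frac z{1+i}\Big),\qquad A_1(z)=A_0(z-1)\,e^{\pi z/2}.
\]
Then $\Lambda_0=(1+i)\Z[i]$, $\Lambda_1=\Lambda_0+1$ and $\Lambda=\Z[i]$. Moreover $|A_j|\nu\simeq\dist(\cdot,\Lambda_j)$, which gives (i) and (ii).

Suppose that $\Lambda$ is interpolating, and let $R$ be a positive integer. There is $f$ with $\|f\|\lesssim R^{2/p}$ that equals $\sigma'$ at the lattice points of $[-R,R]^2$ and vanishes at the other lattice points. If $R<t<2R$ and $\dist(t,\Z)\ge1/4$, the integral of $f/\sigma$ around $[-t,t]^2$ is $2\pi i(2R+1)^2$. On that contour $|f/\sigma|\lesssim|f|\omega$. Integrating in $t$, we get
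\[
 R^3\lesssim\int_{[-2R,2R]^2}|f|\omega\,dA\lesssim R^{2/q}\|f\|\lesssim R^2 ,
\]
which is false for large $R$.

\emph{The disc.} Let $c=2^{2\gamma}>1$, and for $k\ge0$ put
\[
 E_k(z)=\frac{1-cz^{2^k}}{1-c^{-1}z^{2^k}},\qquad
 A_0=\prod_{k\text{ even}}E_k,\qquad A_1=\prod_{k\text{ odd}}E_k .
\]
The zeros of $E_k$ are $2^k$ equally spaced points on the circle of radius $c^{-2^{-k}}$. Hence $\Lambda$ is separated.

Write $L=s(z)$. Since $|E_k(z)|=c\,|\vp_{1/c}(z^{2^k})|$, we have $|E_k|\le c$, and
\[
 |E_k(z)|=c\big(1-O(2^{k-L})\big)\quad(k\le L),\qquad
 |E_k(z)|=1+O\big(e^{-2^{k-L-2}}\big)\quad(k>L).
\]
So there is $k_0$, depending only on $c$, such that the product of those factors of $A_j$ with $|k-L|>k_0$ has modulus comparable to $c^{L/2}\simeq1/\nu(z)$. The remaining factors are bounded in size and in number, which proves (i).

Let $E_k(a)=0$. For $l\ne k$, the number $|a|^{2^l}$ is at least $c^{-1/2}$ or at most $c^{-2}$, so $|E_l(a)|\gtrsim1$. Also
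\[
 |(E_k/\vp_a)(a)|=(1-|a|^2)|E_k'(a)|=\frac{2^k(1-|a|^2)}{|a|(1-c^{-2})}\simeq1 .
\]
This proves (ii).

Finally, suppose that $f\not\equiv0$ vanishes at all points of $\Lambda$ but one. For $t$ near $1$, Jensen's formula shows that the mean of $\log|f|$ on $|z|=t$ is at least
\[
 \sum_{k\ge0}\log^+(ct^{2^k})-C\ \ge\ s(t)\log c-C' .
\]
The mean of $|f|^p$ on this circle is thus at least a constant times $(1-t)^{-2\gamma p}=(1-t)^{1-\beta p}$. Hence $\|f\|^p\gtrsim\int^1 dt/(1-t)=\infty$, and (iii) follows.
\end{proof}

We attach an exponent $\theta$ to the space by setting
\begin{equation}\label{eq:theta}
 \theta=\frac1q\quad\text{on }\DD,\qquad \theta=\frac2q\quad\text{on }\C\text{ when }p<2 .
\end{equation}
On $\C$ with $p\ge2$, we allow $\theta$ to be any number in $(0,1)$.

\begin{proposition}\label{prop:approx}
Let $j\in\{0,1\}$.
\begin{enumerate}
\item $\Lambda_j$ is interpolating for $X^p$.
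\item There is $\eps_0>0$ such that for $a\in\Lambda_j$ and $0<\eps\le\eps_0$ one can find $f_{a,\eps}\in X^p$, vanishing on $\Lambda_{1-j}$, with
\[
 \|f_{a,\eps}\|\lesssim\eps^{\theta-1},\qquad
 \|f_{a,\eps}\,\omega-\delta_a\|_{\ell^p(\Lambda_j)}\lesssim\eps^\theta .
\]
The constants do not depend on $a$ or $\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
By symmetry we take $j=0$. For $a\in\Lambda_0$ let
\[
 h_a=c_a\,\frac{A_0}{\vp_a}\,K_a ,
\]
where the constant $c_a$ is chosen so that $(A_1h_a\omega)(a)=1$. Then $h_a$ vanishes on $\Lambda_0\setminus\{a\}$. By Lemma \ref{lem:crit}, $|c_a|\lesssim1$ in the plane and $|c_a|\lesssim(1-|a|^2)^{-1/p}$ in the disc. Using the maximum principle near $a$, we obtain
\begin{equation}\label{eq:ha}
 |h_a\tom|(z)\lesssim\frac1{1+|z-a|}\quad\text{on }\C,\qquad
 |h_a\tom|(z)\lesssim\Big(\frac{1-|z|^2}{1-|a|^2}\Big)^{1/p}|K_a(z)|\quad\text{on }\DD .
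\end{equation}

(1) We multiply $h_a$ by a kernel. In the plane and in the disc respectively, put
\[
 u_a(z)=A_1(a)\,h_a(z)\,e^{\pi(z-a)\bar a/2},\qquad
 u_a(z)=A_1(a)\,h_a(z)\Big(\frac{1-|a|^2}{1-\bar az}\Big)^{\gamma+1/p}.
\]
Then $(u_a\omega)(b)=\delta_{ab}$ for $b\in\Lambda_0$, and \eqref{eq:ha} gives $|u_a\omega|\lesssim|\tilde P(\cdot,a)|$. By Lemma \ref{lem:schur}, $\sum_av_au_a$ belongs to $X^p$ and interpolates $v\in\ell^p(\Lambda_0)$.

(2) Let $\eps\le\eps_0:=\min(\tilde\eta,1/2)$, and put $\chi(z)=e^{-\eps|s(z)-s(a)|}$. We claim that
\begin{equation}\label{eq:cut}
 \|\chi h_a\tom\|_{L^p(\mu)}\lesssim\eps^{\theta-1}.
\end{equation}
In the plane, \eqref{eq:ha} bounds the $p$-th power of this norm by $C\eps^{p-2}$ if $p<2$, and by $C\log(1/\eps)$ if $p\ge2$. In the disc, the mean of $|K_a|^p$ on every circle centred at $0$ is $O(1-|a|^2)$. Hence each annulus $\{s=k\}$ contributes at most $Ce^{-\eps|k-s(a)|}$ to the $p$-th power, and the sum over $k$ is $O(1/\eps)$. This proves \eqref{eq:cut}.

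Define
\[
 f_{a,\eps}=A_1\,\tilde\Pi(\chi h_a\tom).
\]
This function vanishes on $\Lambda_1$. Since $|A_1|\omega\lesssim\tom$, its norm is $O(\eps^{\theta-1})$.

For $b\in\Lambda_0$ we have $\delta_{ab}=\chi(b)(A_1h_a\omega)(b)$. The function $h_a\tom$ is bounded, so \eqref{eq:repr} applies to it and yields
\[
 (f_{a,\eps}\omega)(b)-\delta_{ab}
 =(A_1\nu)(b)\int_\Omega\tilde P(b,w)\big(\chi(w)-\chi(b)\big)(h_a\tom)(w)\,d\mu(w).
\]
By convexity of the exponential function,
\[
 |\chi(w)-\chi(b)|\le\big(e^{\eps|s(w)-s(b)|}-1\big)\chi(w)
 \le\frac\eps{\tilde\eta}\,e^{\tilde\eta|s(w)-s(b)|}\chi(w).
\]
The error at $b$ is therefore at most $C\eps\int\tilde Q(b,\cdot)\,|\chi h_a\tom|\,d\mu$. Lemma \ref{lem:schur} and \eqref{eq:cut} bound its $\ell^p(\Lambda_0)$ norm by $C\eps^\theta$.
\end{proof}

\begin{remark}\label{rem:ss}
In the plane with $p>2$ no cut-off is needed. By \eqref{eq:ha} the functions $A_1h_a$ are bounded in $X^p$, and so are their analogues for $a\in\Lambda_1$. Thus $\Z[i]$ is dual bounded without being interpolating. This is the known one-variable counterexample mentioned in the introduction.
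\end{remark}

\section{The main result}\label{sec:main}

We return to the product domain. The first lemma contains the positive half of the theorem. We state it for a general measure space, so that it also applies to Gabor systems.

\begin{lemma}\label{lem:loc}
Let $(\Omega,\mu)$ be a $\sigma$-finite measure space, $S\subset\Omega$ a countable set, and $s:\Omega\to\Z^N$ a measurable map. Suppose that $q\ge N$. For $a\in S$, let $k_a\in L^q(\mu)$, $r_a\in L^p(\mu)$ and $K_a\in L^\infty(\mu)$ satisfy the following conditions.
\begin{itemize}
\item[(i)] $\int r_aK_ak_b\,d\mu=\delta_{ab}$ and $\sup_a\|r_a\|_p<\infty$.
\item[(ii)] $\sum_{a:\,s(a)=j}|K_a|^q\le C$ for every $j\in\Z^N$.
\item[(iii)] $\big\|\sum_b|s(b)-s(\cdot)|\,|d_b|\,|k_b|\big\|_q\le C\|d\|_q$ for every finitely supported $d$.
\end{itemize}
Then $\|d\|_q\lesssim\|\sum_bd_bk_b\|_q$ for every finitely supported $d$.
\end{lemma}

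\begin{proof}
For large $T$, define on $\Z^N$
\[
 \chi(j)=\max\Big(0,\ 1-\frac{\log(1+|j|)}{\log T}\Big).
\]
This function has finite support, and $\chi(0)=1$. If $|e|=1$, then $|\chi(j+e)-\chi(j)|$ is at most $C/((1+|j|)\log T)$, and it vanishes for $|j|>T$. Since $q\ge N$, we have $\sum_{|j|\le T}(1+|j|)^{-q}\lesssim\log T$. Hence
\[
 \delta_T:=\max_{|e|=1}\|\chi(\cdot+e)-\chi\|_{\ell^q}\lesssim(\log T)^{1/q-1}\longrightarrow0
 \qquad(T\to\infty).
\]
Joining $u$ to $v$ by a lattice path, we get
\begin{equation}\label{eq:lip}
 \|\chi(u-\cdot)-\chi(v-\cdot)\|_{\ell^q}\le\delta_T|u-v|\qquad(u,v\in\Z^N).
\end{equation}

Put
\[
 F=\sum_bd_bk_b,\qquad F_j=\sum_b\chi(s(b)-j)\,d_bk_b .
\]
By (i), $d_a=\int r_aK_aF_{s(a)}\,d\mu$. H\"older's inequality and (ii) give
\begin{equation}\label{eq:holder}
 \sum_a|d_a|^q\lesssim\sum_j\int\sum_{a:\,s(a)=j}|K_a|^q\,|F_j|^q\,d\mu
 \lesssim\int\sum_j|F_j|^q\,d\mu .
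\end{equation}
Next, for $w\in\Omega$,
\[
 F_j(w)=\chi(s(w)-j)F(w)+\sum_b\big(\chi(s(b)-j)-\chi(s(w)-j)\big)\,d_bk_b(w).
\]
Take the $\ell^q$ norm in $j$. By Minkowski's inequality and \eqref{eq:lip},
\[
 \Big(\sum_j|F_j(w)|^q\Big)^{1/q}
 \le\|\chi\|_{\ell^q}|F(w)|+\delta_T\sum_b|s(b)-s(w)|\,|d_b|\,|k_b(w)| .
\]
Inserting this in \eqref{eq:holder} and using (iii), we find
\[
 \|d\|_q\le C\|\chi\|_{\ell^q}\|F\|_q+C\delta_T\|d\|_q ,
\]
with $C$ independent of $T$ and $d$. It remains to fix $T$ so that $C\delta_T\le1/2$.
\end{proof}

The second lemma provides the counterexamples. For each factor $\Omega_i$, let $\Lambda_0^i$, $\Lambda_1^i$ and $\theta_i$ be as in Section \ref{sec:one}. Define
\begin{equation}\label{eq:S}
 S=S_0\cup S_1,\qquad S_j=\Lambda_j^1\times\dots\times\Lambda_j^r .
\end{equation}

\begin{lemma}\label{lem:prod}
The sequence \eqref{eq:S} is separated and is not interpolating for $X^p$. It is dual bounded if $\Theta:=\theta_1+\dots+\theta_r>1$.
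\end{lemma}

\begin{proof}
The sequence is separated because it lies in a product of separated sequences.

Let $\eps>0$. By Lemma \ref{lem:crit}(iii), the inequality \eqref{eq:lower} fails in each factor. So there are finitely supported sequences $d_j^i$ on $\Lambda_j^i$, with $\|d_0^i\|_q+\|d_1^i\|_q=1$, whose functionals $L_j^i=L_{d_j^i}$ satisfy
\[
 \|L_0^i-L_1^i\|\le\eps .
\]
Each $\Lambda_j^i$ is separated and interpolating, so $\|L_j^i\|\simeq\|d_j^i\|_q$. For small $\eps$ it follows that $\|d_0^i\|_q\simeq\|d_1^i\|_q\simeq1$.

By Fubini's theorem, the norm of a tensor product of such functionals on $X^p$ is at most the product of their norms. Changing one factor at a time, we obtain
\[
 \|L_0^1\otimes\dots\otimes L_0^r-L_1^1\otimes\dots\otimes L_1^r\|\lesssim\eps .
\]
This difference is $L_d$ for a sequence $d$ on $S$. Since $S_0$ and $S_1$ are disjoint, $\|d\|_q\ge\prod_i\|d_0^i\|_q\gtrsim1$. Thus \eqref{eq:lower} fails for $S$.

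Now assume $\Theta>1$. By symmetry it suffices to construct $\rho_a$ for $a\in S_0$. In the $i$-th variable, put $f_0^i=0$, and for $k\ge1$ let $f_k^i$ be the function $f_{a_i,2^{-k}\eps_0}$ of Proposition \ref{prop:approx}(2). By part (1) of that proposition there are functions $U_k^i$, $k\ge0$, with
\[
 U_k^i\,\omega=\delta_{a_i}-f_k^i\,\omega\quad\text{on }\Lambda_0^i,\qquad
 \|U_k^i\|\lesssim2^{-k\theta_i}.
\]
The function $W_k^i=f_{k+1}^i-f_k^i$ satisfies
\[
 W_k^i=0\ \text{ on }\Lambda_1^i,\qquad W_k^i=U_k^i-U_{k+1}^i\ \text{ on }\Lambda_0^i,\qquad
 \|W_k^i\|\lesssim2^{k(1-\theta_i)} .
\]
Define
\[
 \rho_a=\sum_{k\ge0}\ \sum_{i=1}^r\
 U_{k+1}^1\otimes\dots\otimes U_{k+1}^{i-1}\otimes W_k^i\otimes U_k^{i+1}\otimes\dots\otimes U_k^r .
\]
Each term has norm $O(2^{k(1-\Theta)})$. So the series converges in $X^p$, and $\|\rho_a\|$ is bounded independently of $a$.

Every term vanishes on $S_1$, because of its factor $W_k^i$. On $S_0$ the inner sum telescopes to
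\[
 U_k^1\otimes\dots\otimes U_k^r-U_{k+1}^1\otimes\dots\otimes U_{k+1}^r .
\]
These products tend to $0$ as $k\to\infty$, so $\rho_a=U_0^1\otimes\dots\otimes U_0^r$ on $S_0$. Hence $(\rho_a\omega)(b)=\delta_{ab}$ for all $b\in S$.
\end{proof}

We can now state the main result. Theorem \ref{thm:intro} consists of the cases $m=0$ and $n=0$.

\begin{theorem}\label{thm:main}
Let $\Omega=\DD^m\times\C^n$, $N=m+2n\ge1$ and $1<p<\infty$.
\begin{enumerate}
\item If $p\le N/(N-1)$, then a sequence is interpolating for $X^p$ if and only if it is dual bounded.
\item If $p>N/(N-1)$, then the sequence \eqref{eq:S} is dual bounded and is not interpolating for $X^p$.
\end{enumerate}
\end{theorem}

Before the proof we give some consequences.

\begin{remark}\label{rem:lattice}
In $F^p(\C^n)$, the sequence \eqref{eq:S} is the lattice
\[
 \big((1+i)\Z[i]\big)^n+\{0,(1,\dots,1)\}.
\]
Its density is $2^{1-n}$, while the critical density is $1$. It does not depend on $p$, and by Lemma \ref{lem:prod} it is interpolating for no $F^p(\C^n)$ with $1<p<\infty$. So in Fock spaces, lowering the exponent within this range does not turn dual boundedness into interpolation.
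\end{remark}

For the Hardy space $H^p(\DD^d)$, dual boundedness and interpolation are defined as before, with $\omega(a)=\prod_i(1-|a_i|^2)^{1/p}$. We call $T\subset\DD^d$ a \emph{Carleson sequence} if, for every $1<t<\infty$,
\[
 \sum_{a\in T}|f(a)|^t\prod_i(1-|a_i|^2)\lesssim\|f\|_{H^t}^t .
\]

\begin{corollary}\label{cor:hardy}
Let $1<p<\infty$, let $m>q$ be an integer, and let $d\ge2m$. There is a Carleson sequence in $\DD^d$ that is dual bounded and not interpolating for $H^p(\DD^d)$. In particular, for $d\ge6$ there is a uniformly minimal Bessel sequence of normalized Szeg\H{o} kernels in $H^2(\DD^d)$ that is not a Riesz sequence.
\end{corollary}

\begin{proof}
By a theorem of Horowitz and Oberlin \cite{HO}, the restriction $\Delta f(u)=f(u,u)$ is bounded from $H^t(\DD^2)$ to $A_0^t(\DD)$ for $1<t<\infty$. Its adjoint for the exponent $q$ is
\[
 Eg(z,w)=\frac1\pi\int_\DD\frac{g(u)\,dA(u)}{(1-z\bar u)(1-w\bar u)} .
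\]
So $E$ is bounded from $A^p_0(\DD)$ to $H^p(\DD^2)$, and $\Delta E$ is the identity by the Bergman reproducing formula.

Put $\iota(u)=(u_1,u_1,\dots,u_m,u_m,0,\dots,0)$. Applying the above in each pair of variables and using Fubini's theorem, we see that $f\mapsto f\circ\iota$ maps $H^t(\DD^d)$ boundedly into $A_0^t(\DD^m)$, with a bounded right inverse for $t=p$. The Hardy weight at $\iota(u)$ is $\prod_i(1-|u_i|^2)^{2/p}$, which is the weight of $A_0^p(\DD^m)$ at $u$.

Consequently $\iota(S)$ is dual bounded, or interpolating, exactly when $S$ is. It is a Carleson sequence when $S$ is separated. Since $m>q$ means $p>m/(m-1)$, we may take for $S$ the sequence of Theorem \ref{thm:main}(2).
\end{proof}

\begin{question*}
Is every dual bounded Carleson sequence interpolating for $H^2(\DD^d)$ when $2\le d\le5$? The arguments of this paper do not decide these cases.
\end{question*}

For $b=(x,\xi)\in\R^{2n}$ and $g\in L^2(\R^n)$, write $g_b(t)=e^{2\pi i\xi\cdot t}g(t-x)$.

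\begin{corollary}\label{cor:gabor}
Let $g\ne0$ be a Schwartz function on $\R$, and let $S\subset\R^2$ be any countable set. If $(g_b)_{b\in S}$ is uniformly minimal in $L^2(\R)$, then it is a Riesz sequence and it is not complete. In particular, no ordering of a system $(g_b)_{b\in S}$ is a Schauder basis of $L^2(\R)$.

For $n\ge2$ there is a Gaussian Gabor system on a lattice that is uniformly minimal in $L^2(\R^n)$ and is not a Riesz sequence.
\end{corollary}

\begin{proof}
Normalize $\|g\|_2=1$. Then $Vf(w)=\langle f,g_w\rangle$ defines an isometry from $L^2(\R)$ into $L^2(\R^2)$. Let $(\gamma_a)$ be a bounded system biorthogonal to $(g_a)$. The set $S$ is separated, since $|\langle g_a,g_b\rangle|\to1$ as $|a-b|\to0$.

We apply Lemma \ref{lem:loc} with $p=N=2$, with $s$ the integer part, and with
\[
 k_b=Vg_b,\qquad r_a=\overline{V\gamma_a},\qquad K_a=1 .
\]
Condition (i) is biorthogonality and (ii) is separation. Since $|k_b(w)|=|Vg(w-b)|$ and $Vg$ decreases rapidly, Schur's test gives both (iii) and the upper Riesz bound. The lemma gives the lower bound.

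By the non-uniform Balian--Low theorem of \cite{GOR}, no Gabor system with a window in the Feichtinger algebra is a Riesz basis. This algebra contains the Schwartz class, so our system is not complete. The statement on Schauder bases follows because a normalized Schauder basis is complete and uniformly minimal.

For the last assertion, the Bargmann transform carries the time-frequency shifts of $e^{-\pi|t|^2}$ to multiples, of constant modulus, of the normalized kernels of $F^2(\C^n)$. Now use Theorem \ref{thm:main}(2) and Remark \ref{rem:lattice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) The hypothesis means that $q\ge N$. We already know that interpolating sequences are dual bounded. Conversely, let $S$ be dual bounded, with dual system $(\rho_a)$. Then $S$ is separated. We apply Lemma \ref{lem:loc} with
\[
 k_b=P(b,\cdot),\qquad r_a=\rho_a\omega ,
\]
and with the kernels $K_a$ of Section \ref{sec:prelim}.

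The product $\rho_aK_a$ belongs to $X^p$, so \eqref{eq:repr} gives
\[
 \int r_aK_ak_b\,d\mu=(\rho_aK_a\omega)(b)=\delta_{ab}.
\]
This is condition (i). Condition (ii) is Lemma \ref{lem:layer}. For (iii), note that
\[
 |s(b)-s(w)|\,|P(b,w)|\le\eta^{-1}Q(b,w),
\]
and that $d\mapsto\sum_bd_bQ(b,\cdot)$ is the adjoint of the operator from $L^p(\mu)$ to $\ell^p(S)$ in Lemma \ref{lem:schur}.

Hence $\|d\|_q\lesssim\|F\|_q$, where $F=\sum_bd_bP(b,\cdot)$. For $g\in L^p(\mu)$ we have $\int Fg\,d\mu=L_d(\Pi g)$ by \eqref{eq:proj}, so $\|F\|_q\le\|\Pi\|\,\|L_d\|$. This proves \eqref{eq:lower}, and $S$ is interpolating.

(2) Here $q<N$. By Lemma \ref{lem:prod} we only have to check that $S$ is dual bounded.

If $p<2$ or $n=0$, then \eqref{eq:theta} gives $\Theta=N/q>1$. If $p\ge2$, $n\ge1$ and $r\ge2$, we may take $\theta_i$ as close to $1$ as we like in one of the planes. The other $\theta_i$ are positive, so again $\Theta>1$. In both cases Lemma \ref{lem:prod} applies. The only remaining case is $\Omega=\C$ with $p>2$, which is covered by Remark \ref{rem:ss}.
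\end{proof}

\end{document}
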